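\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\om{\Omega}
\def\nab{\nabla}
\def\p{\partial}
\def\hal{\frac12}
\def\mr{\mathbb R}
\def\hex{h_{\rm ex}}
\def\et{e_\triangle}
\def\vt{v_\triangle}
\def\lr{|\log r|}
\def\1{\mathbf 1}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\Y{\mathcal Y}

\title{Long-Range Order of the Abrikosov Lattice\\ in Finite Superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vortices of two-dimensional Ginzburg-Landau minimizers are ordered on the scale of the whole sample, for applied fields between a power of $|\log\ep|$ and a small power of $1/\ep$. In a film whose thickness vanishes at the rim with an exponent larger than one, the zeros of every minimizer form, on compact subsets, one perfect triangular crystal. There are no defects, the zeros are close in mean square to the sites of a single rigid lattice, and the minimal energy is determined up to a \emph{total} error $o(1)$. For any positive exponent the lattice has a single orientation. For the usual functional, with constant thickness and about $N$ vortices, we reduce the $o(N)$ remainder of Sandier and Serfaty to $O(\sqrt N)$, and show that locally there are $O(\sqrt N)$ defects and the limiting orientation has bounded variation.
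\end{abstract}

\noindent{\bf keywords:} Ginzburg-Landau, Abrikosov lattice, crystallization, long-range order, vortex balls, renormalized energy.

\section*{Introduction}

This paper concerns the arrangement of the vortices, i.e.\ the zeros of $u$, for minimizers of
$$G_\ep(u,A)=\hal\int_\om\rho\Big(|\nab_Au|^2+\frac{(1-|u|^2)^2}{2\ep^2}\Big)+\frac{\lambda^2}2\int_\om(\curl A-\hex)^2 .$$
Here $\om\subset\mr^2$ is bounded, $u$ is the complex order parameter, $A$ is the magnetic potential, $\nab_A=\nab-iA$, $\ep$ is small and $\hex$ is the applied field. For $\rho\equiv1$ and $\lambda=1$ this is the usual Ginzburg-Landau functional. For $\lambda=\infty$, which means that $\curl A=\hex$ is imposed, it is the model of Chapman-Du-Gunzburger \cite{cdg} for a thin film of thickness $\rho$.

Abrikosov \cite{ab} predicted that the vortices form a lattice, and the lattices seen in experiments are triangular and extend over very many periods. Sandier and Serfaty set out to derive this from energy minimization. In \cite{ss1} they localized the ball construction of Jerrard \cite{j} and Sandier \cite{s1}, and obtained lower bounds with an error $o(1)$ per vortex; they also noted that such bounds apply to weighted energies. In \cite{ss2} they deduced an expansion of $\min G_\ep$ with remainder $o(N)$, $N$ being the number of vortices. They showed that almost every blow-up of a minimizer minimizes a renormalized energy $W$, and conjectured that the triangular lattice minimizes $W$.

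Computer-assisted proofs of that conjecture appeared recently. One is direct \cite{o2}. Another \cite{o1} establishes the planar universal optimality conjectured by Cohn-Kumar \cite{ck}, which suffices by Petrache-Serfaty \cite{ps}. Uniqueness among periodic configurations is studied by Faulhuber-Petersen \cite{fp}, and Muratov-Simon \cite{ms} have announced defect bounds for point charges on tori.

These results do not say that a superconductor contains a crystal. Since $W$ is an energy per unit area, an error $o(N)$ leaves room for $o(N)$ defects, and for a powder of randomly oriented grains, each of vanishing size. A vacancy costs an energy of order $1$, and a grain boundary across the sample an energy of order $\sqrt N$. To see them one must compute an energy of order $N|\log\ep|$ with that precision. We do so here, and obtain order on the scale of $\om$. The closest results we know of are those of \cite{v1,v2}, on the selection of a single crystal in trapped condensates rotating so fast that the wave function is nearly in the lowest Landau level. There the cores overlap and the energy is a quartic form. We work in the opposite regime, that of \cite{ss1,ss2}, with small cores and logarithmic interaction.

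The method has three steps. First, the ball construction and a duality argument bound $G_\ep$ from below by the Coulomb energy of a well separated subset of the vortices, carrying the charges $\sqrt\rho$. The errors made in the cores add up to $o(1)$.

Second, we split the Coulomb kernel into a nonnegative function $P$ vanishing on the lattice, and a function whose Fourier transform $Q$ is nonnegative and vanishes on the dual lattice. This plays the role that mass displacement has in \cite{ss1}: the energy in excess of the lattice value becomes a sum of nonnegative terms. From \cite{o1} we use only the existence of such a splitting for each Gaussian. That the splittings can be integrated, and that $P$ grows quadratically near the nearest-neighbour distance, will follow from Poisson summation.

Third, we compare with a test configuration. What remains is essentially the cost of ending the lattice at the boundary. It is $O(\sqrt N)$ for constant thickness and $o(\sqrt N)$ for a tapered film. For sufficiently fast tapering it tends to zero. We can then identify the term of order one in the energy, and no energy is left for a defect.

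\section{Statement of the main results}

Let $\om$ be bounded, smooth and simply connected, and fix $\lambda\in(0,\infty]$. We assume either that $\rho\equiv1$, in which case we set $k=0$, or that $\rho\in C^\infty(\om)$ and, for some $k>0$,
$$\rho\ge c\dist(\cdot,\p\om)^k,\qquad |D^j\rho|\le C_j\dist(\cdot,\p\om)^{k-j}\quad(j\ge0).$$
Thus $k=\hal$ for a flat ellipsoid, $k=1$ for a lens, and $k>1$ for a film that meets its substrate tangentially. The field satisfies
\begin{equation}\label{range}|\log\ep|^q\le\hex\le\ep^{-\alpha},\end{equation}
where $\alpha>0$ is small and $q$ is large, both depending only on $k$. For $k=0$ one may take $q=4$. We put $R=\sqrt{\hex/2\pi}$ and $N=R^2|\om|$.

Let $\Lambda=\ell(\mathbb Z+e^{i\pi/3}\mathbb Z)$, with $\ell^2=2/\sqrt3$, be the triangular lattice of density one, and $\Lambda^*$ its dual. A \emph{copy} of a lattice is its image under a rigid motion. Let $H$ be the periodic solution of mean zero of $-\Delta H=2\pi(\sum_{p\in\Lambda}\delta_p-1)$. Writing $\langle\cdot\rangle$ for the mean over a period, we set
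$$H_0=\lim_{x\to0}\big(H(x)+\log|x|\big),\qquad \sigma=\langle H^2\rangle=\sum_{\xi\in\Lambda^*\setminus0}\frac1{4\pi^2|\xi|^4}.$$
Let $u_0=f_0(|x|)x/|x|$ be the radial vortex, and $\gamma$ the limit as $t\to\infty$ of $\int_{B(0,t)}\big(\hal|\nab u_0|^2+\frac14(1-|u_0|^2)^2\big)-\pi\log t$, as in \cite{bbh}. Finally
$$\et=\pi\log\frac1{\ep R}+\gamma+\pi H_0,\qquad m=\frac{\et}{2\pi}-\frac14 .$$
The number $\et$ is the energy per vortex of the lattice, and $m$ is comparable to $|\log\ep|$.

Fix $L\ge10$ and $0<\tau<\frac1{10}$. We call $x$ a \emph{defect point} of a set $X$ unless there is a copy $\Lambda'$ of $\Lambda$ such that $X\cap B(x,L)\subset\Lambda'+B(0,\tau)$, and each $B(p,\tau)$ with $p\in\Lambda'\cap B(x,L)$ contains exactly one point of $X$.

Let $Z_\ep$ be the zero set of a minimizer of $G_\ep$. For $K\subset\om$ compact, the \emph{number of defects} ${\rm Def}_\ep(K)$ is the least number of unit discs covering the defect points of $RZ_\ep$ that lie in $RK$. The \emph{orientation} is $\Psi_\ep(x)=e^{6i\theta}$, where $\theta$ is the angle of the segment from the zero nearest to $x$ to the zero nearest to that one. Ties are broken in any measurable way, and $\Psi_\ep=1$ where this is undefined.

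Both theorems hold for arbitrary minimizers and arbitrary $K,L,\tau$, as $\ep\to0$ under \eqref{range}.

\begin{theo}\label{th1} Assume $k>1$ and $\lambda=\infty$.
\begin{enumerate}
\item (Energy) We have
$$\min G_\ep=\et R^2\int_\om\rho-(2m^2+\sigma)\int_\om|\nab\sqrt\rho|^2+o(1).$$
\item (No defects) For $\ep$ small, the zeros in $K$ are nondegenerate and of degree $+1$, and ${\rm Def}_\ep(K)=0$.
\item (Positional order) There are a copy $\Lambda_\ep$ of $R^{-1}\Lambda$ and an injective map $p:Z_\ep\cap K\to\Lambda_\ep$ such that, with $z,z'$ ranging over $Z_\ep\cap K$,
\begin{equation}\label{pos}
\frac1N\sum_zR^2|z-p(z)|^2+\sum_{R|z-z'|\le3\ell/2}R^2\big|(z-z')-(p(z)-p(z'))\big|^2\longrightarrow0 .\end{equation}
\end{enumerate}
\end{theo}

\begin{theo}\label{th2} Let $\lambda\in(0,\infty]$.
\begin{enumerate}
\item (Constant thickness) If $\rho\equiv1$, then
$$\min G_\ep=N\et-\sqrt\pi\Big(\frac43m^{3/2}+\hal m^{1/2}\Big)R|\p\om|+O(\sqrt N),$$
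and ${\rm Def}_\ep(K)\le C\sqrt N$. Moreover $\{\Psi_\ep\}$ is precompact in $L^1(\om)$ as $\ep\to0$, and every limit belongs to $BV_{\rm loc}(\om;S^1)$.
\item (Tapered samples) If $k>0$, then
$${\rm Def}_\ep(K)\le C|\log\ep|^3N^{(1-k)_+/2},$$
and there are constants $c_\ep\in S^1$ such that $\Psi_\ep-c_\ep\to0$ in $L^1(\om)$.
\end{enumerate}
\end{theo}

\begin{remark} The second sum in \eqref{pos} is not divided by $N$. The first one gives Bragg peaks of full intensity: if $K$ has nonempty interior and $\xi$ is a reciprocal vector of $\Lambda_\ep$ of length $O(R)$, the average of $e^{2\pi i\xi\cdot z}$ over $Z_\ep\cap K$ has modulus tending to $1$.
\end{remark}

\begin{remark} The upper bound in \eqref{range} corresponds to the hypothesis $G_\ep\le\ep^{-\beta}$ of \cite{ss1}, while the $o(N)$ expansion of \cite{ss2} holds in a wider range of fields. We do not treat fields of order $\ep^{-2}$. For $\rho\equiv1$ we do not decide whether the limiting orientation is constant, or piecewise constant.
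\end{remark}

We write $\widehat f(\xi)=\int fe^{-2\pi ix\cdot\xi}dx$. The following result of \cite{o1} (see Sections 1.2 and 2.2 there) is our only computer-assisted input. Its statement is covered by the Lean formalization released with that work.

\begin{theoA} For every $t>0$ there is a real radial Schwartz function $f_t$ on $\mr^2$ such that $f_t\le e^{-\pi t|x|^2}$, with equality on $\Lambda\setminus0$, and $\widehat f_t\ge0$, with equality on $\Lambda^*\setminus0$.
\end{theoA}

Section 2 reduces the energy to that of point charges. In Section 3 we state the splitting of the Coulomb kernel and derive the lower bound. Section 4 contains the upper bound, and Section 5 the proofs of the theorems. The splitting is established in Section 6.

\section{Use of the ball construction and reduction to point charges}

\subsection{Blow-up and notation}
We dilate by $R$, keeping the letters $u,A$. Let $\om'=R\om$, $\ep'=R\ep$, $s=\dist(\cdot,\p\om')$ and $\eta=\sqrt{\rho(\cdot/R)}$. The energy becomes
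$$G=\int_{\om'}\eta^2\Big(\hal|\nab_Au|^2+\Pi\Big)+\frac{\lambda^2R^2}2\int_{\om'}(\curl A-2\pi)^2,\qquad\Pi=\frac{(1-|u|^2)^2}{4\ep'^2}.$$
The weight $\eta$ is comparable to $(s/R)^{k/2}$, and $|D^j\eta|\le C_j\eta s^{-j}$. In particular $\eta(y)\le C\eta(x)(1+|x-y|)^{k/2}$ if $s(x)\ge1$. We set
$$r=\ep'^{1/100},\quad w=\frac2m+\sqrt{\frac m\pi},\quad\omega=\{s>w\},\quad\zeta=\min\big(m,\pi(w-s)_+^2\big).$$
We denote by $\chi_t$ a smooth cutoff equal to $0$ for $s\le t$ and to $1$ for $s\ge2t$, with $|D^j\chi_t|\le C_jt^{-j}$, and we let $\chi=\chi_{w/4}$. Since $m=50\lr+O(1)$,
\begin{equation}\label{zeta}\zeta\ge12\lr\quad\text{wherever }\chi<1.\end{equation}

Errors will be measured by
$$b=R\quad(k=0),\qquad b=m^3R^{(1-k)_+}\quad(k>0).$$
We have $\log R\le Cm$. Integrating powers of $s$ and taking $q$ large, we get $m^2\le Cb$ and
\begin{align}
&m\int_{s<2w}\eta^2+m^2\int_{s>w/4}\eta^2s^{-2}\le Cb=o(R)&&\text{if }k>0,\label{int1}\\
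&m^{10}\Big(\int_{s<10m}(\eta^2+|\nab\eta|^2)+\int_{s>1}\eta^2s^{-3}\Big)\to0&&\text{if }k>1.\label{int2}
\end{align}
Indeed the integrals in \eqref{int2} are $O(m^{k+1}R^{-c})$ with $c=c(k)>0$.

The main term of the energy will be
$$M=\D(\vp_0)+\frac\pi2\int_\omega\eta^2,\quad\text{where}\quad\D(\vp)=-2\pi\int\vp-\hal\int\frac{|\nab\vp|^2}{\eta^2},\quad\vp_0=-\eta^2(m-\zeta).$$
Note that $\vp_0=0$ for $s\le2/m$, that $|\nab\vp_0|\le Cw\eta^2$ outside $\omega$, and that $2\pi m+\frac\pi2=\et$. Using normal coordinates near $\p\om'$ when $k=0$, we find
\begin{equation}\label{M}
M=\begin{cases}\et|\omega|+\frac23\pi^2w^3|\p\om'|+O(R)&\text{if }k=0,\\[2pt]
\et\int\eta^2+O(b)&\text{if }k>0,\\[2pt]
\et\int\eta^2-2m^2\int|\nab\eta|^2+o(1)&\text{if }k>1.\end{cases}\end{equation}

From now on $(u,A)$ is a minimizer. Truncation shows that $|u|\le1$. Proposition \ref{up}, whose proof is independent of what follows, gives $G\le CmR^2$.

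\subsection{Zeros and vortex balls}

\begin{lem}\label{zeros} There is $L_0$ such that, for $\ep$ small, the zeros $z$ of $u$ in $\{s\ge1\}$ are nondegenerate, the discs $B(z,L_0\ep')$ are disjoint, and $\int_{B(z,L_0\ep')}\Pi\ge2\pi/5$.
\end{lem}
\begin{proof} Blow up at scale $\ep'$ around any sequence of such zeros. The rescaled magnetic field tends to $0$ in $L^2$, so in a local Coulomb gauge the potential tends to $0$ in $H^1_{\rm loc}$. Also $\eta/\eta(z)\to1$ in $C^1_{\rm loc}$. By elliptic regularity a subsequence converges in $C^1_{\rm loc}$ to a locally minimizing solution of $-\Delta v=v(1-|v|^2)$ with $v(0)=0$. By \cite{mi,s2}, $v$ is $u_0$ or $\bar u_0$ up to a phase. This map has one zero, which is nondegenerate, and $\frac14\int(1-|u_0|^2)^2=\pi/2$ by Pohozaev's identity.
\end{proof}

Let $\beta>0$ be a small universal constant, and $e=\hal|\nab_Au|^2+\Pi+\hal(\curl A)^2$. If $\alpha$ is small,
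$$\int_{s>1/m}e\le C(Rm)^kmR^2\le\tfrac12\ep'^{-\beta}.$$
We apply \cite[Proposition 2.1]{ss1} on $\{s>1/m\}$, with core parameter $\sqrt2\ep'$, total radius $r_0=r\ep'^{3\beta}$ and $\overline C=\ep'^{-\beta}$. It provides disjoint balls of total radius at most $r_0$, covering $\{|u|<\hal\}$ away from the boundary, with the following alternative. Either their energy is at least $\overline C\log(r_0/\sqrt2\ep')$, which is impossible here, or each interior ball of degree $d$ has energy at least $\pi|d|(\log(r_0/\ep'\overline C)-C)$.

Let $\A$ be the set of the centres $a\in\{s>2/m\}$ of the balls $B_a$ of degree $d_a\ne0$. With a universal $C$ we have
\begin{equation}\label{crude}
\int_{B_a}\Big(e-\frac\Pi2\Big)\ge|d_a|\big(c_r-C\beta\lr\big),\qquad c_r:=\pi\log\frac r{\ep'}+\gamma .\end{equation}
In particular $\#\A\le\ep'^{-\beta}$. We record that
\begin{equation}\label{chem}c_r-2\pi m=-\pi\big(\lr+H_0-\tfrac12\big).\end{equation}
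Let $j=(iu,\nab_Au)$ and $\mu=\curl j+\curl A$. The Jacobian estimate (\cite{jso}, \cite[Theorem 6.1]{book}) gives, for Lipschitz $\vp$ supported in $\{s\ge2/m\}$,
\begin{equation}\label{jac}
\Big|\int\vp\,\mu-2\pi\sum_{a\in\A}d_a\vp(a)\Big|\le Cr\ep'^{2\beta}\|\nab\vp\|_\infty .\end{equation}

Let $\A_+=\{a\in\A: d_a>0,\ s(a)>w/4\}$. Let $I$ be the set of those $a\in\A_+$ that have $d_a=1$ and are at distance at least $r^{3/4}$ from the rest of $\A$. For $a\in I$ we \emph{replace $B_a$ by $B(a,r)$}. The $B_a$ remain disjoint, and
\begin{equation}\label{sharp}
\int_{B_a}e\ge c_r+\hal\Big(\int_{B_a}\Pi-\pi\log2\Big)_+-C\ep'^{2\beta}\qquad(a\in I).\end{equation}
This follows from Jerrard-Spirn \cite[Theorem 1.3]{js}: if the norm $\kappa$ of $\det\nab v-\pi\delta_a$ in $\dot W^{-1,1}(B(a,r))$ is at most $r/4$, then
$$\int_{B(a,r)}\hal|\nab v|^2+\frac{(1-|v|^2)^2}{4\ep'^2}\ge c_r-C\frac{\ep'}r\sqrt{\log\frac r{\ep'}}-C\frac\kappa r .$$
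Indeed, in the Coulomb gauge of $B(a,r)$ we have $\|A\|_{L^2}\le Cr\ep'^{-\beta/2}$, so dropping $A$ changes the kinetic energy by $O(r\ep'^{-\beta})$. Since $\mu=2\det\nab u+\curl((1-|u|^2)A)$, \eqref{jac} gives $\kappa\le Cr\ep'^{2\beta}$. Using the estimate once with $\ep'$ and once with $\sqrt2\ep'$ yields \eqref{sharp}.

\subsection{The dual lower bound}
Fix a radial Schwartz probability density $\vartheta$ such that
\begin{equation}\label{theta}
\widehat\vartheta=0\ \text{ for }|\xi|\ge\tfrac14,\qquad\frac{1-\widehat\vartheta^2}{2\pi|\xi|^2}\ge\frac32\ \text{ for }|\xi|\le\tfrac14 .\end{equation}
It suffices to normalize the square of a real radial band-limited function and dilate it enough. The kernel $\Gamma(x)=\int\log_+(|y|/|x|)\vartheta(y)\,dy$ is nonnegative and decays rapidly with its derivatives. It differs from $-\log|x|$ by a smooth function, and $-\Delta\Gamma=2\pi(\delta_0-\vartheta)$.

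Let $S'$ be a maximal $r^{3/4}$-separated subset of $\A_+$; it contains $I$. Let $S$ be a maximal $\ell_0$-separated subset of $S'$, where the constant $\ell_0<\hal$ is chosen below. With $\delta^r_a$ the uniform probability measure on $\p B(a,r)$, define
$$\nu=\sum_{a\in S}\eta(a)\delta_a^r-\eta\1_\omega,\qquad\psi=\Gamma*\nu .$$
On $\{s\ge2\}$ we have
\begin{equation}\label{psi}
-C_1\le\frac{\psi(x)}{\eta(x)}-\log_+\frac1{\max(r,\dist(x,S))}\le C(\ell_0),\end{equation}
and $C_1$ is independent of $\ell_0$ because $\Gamma\ge0$. In particular $\psi/\eta$ is bounded in $L^2$ on unit discs. The vortices and zeros not accounted for by $S$ are measured by
$$\Y=\sum_{a\in\A\setminus(S\cap I)}\eta^2(a)+\int_{\om'\setminus\bigcup_IB_a}\eta^2\Pi+\sum_{a\in I}\eta^2(a)\Big(\int_{B_a}\Pi-\pi\log2\Big)_+ .$$
Finally let
$$n=1-\frac1{2\pi}\dv\frac{\nab\vp_0}{\eta^2},\qquad g=\eta(n\chi-\1_\omega),\qquad V=-\chi\eta\dv\frac{\nab(\chi\eta)}{\eta^2}.$$
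On $\{s\ge w/4\}$ we have $|n|\le C$ and $|V|\le Cs^{-2}$. In $\omega$, $n=1+\frac m{2\pi}\Delta\log\eta^2$ and $V=\eta\Delta(1/\eta)$. If $k=0$, then $g=O(w/R)$ outside $\omega$.

\begin{pro}\label{red} If $\ell_0$ is small enough, then
\begin{multline*}
G\ge\D(\vp_0)+(c_r-2\pi m)\sum_{a\in S}\eta^2(a)+2\pi\int\psi\,d\nu-\hal\int_{\mr^2}|\nab\psi|^2\\
+\frac\Y2-\hal\int V\psi^2-2\pi\int g\psi-\frac{Cm^2}{\lambda^2}-o(1).\end{multline*}
\end{pro}
\begin{proof} {\em Step 1: the test function.} For $a\in S'\setminus S$ consider, on $B(a,\ell_0)$,
$$\psi_a(x)=\eta(x)\Big(\log\frac1{\max(r,|x-a|)}-C_1-1\Big).$$
On this disc $\dist(x,S)\le2\ell_0$, so \eqref{psi} gives $\psi_a-\psi<\eta\log(\ell_0/|x-a|)$. Hence the maximum $\tilde\psi$ of $\psi$ and of all the $\psi_a$ is Lipschitz. We take $\vp=\vp_0+\chi\eta\tilde\psi$. Then $|\vp|\le Cm$ and $|\nab\vp|\le C/r$. On $B_a$ with $a\in I$ we have the better bound $|\nab\vp|\le Cr^{-3/4}$, because the truncated logarithm centred at $a$ is constant there.

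For $\vp_1$ supported in $\{s\ge w/4\}$, integration by parts gives
$$\D(\vp_0+\vp_1)=\D(\vp_0)-2\pi\int n\vp_1-\hal\int\eta^{-2}|\nab\vp_1|^2 .$$
It also gives $\int\eta^{-2}|\nab(\chi\eta\psi)|^2=\int\chi^2|\nab\psi|^2+\int V\psi^2$. The Dirichlet integral of a maximum is at most the sum of the Dirichlet integrals. Therefore, with $C$ independent of $\ell_0$,
\begin{multline}\label{Dphi}
\D(\vp)\ge\D(\vp_0)-2\pi\int(\eta\1_\omega+g)\psi-\hal\int(|\nab\psi|^2+V\psi^2)\\
-\sum_{a\in S'\setminus S}\eta^2(a)\Big(\pi\chi^2(a)\log\frac{\ell_0}r+C\Big).\end{multline}

{\em Step 2: duality.} Let $\mathcal B=\bigcup_\A B_a$. Outside $\mathcal B$ we use
$$\hal\eta^2|\nab_Au|^2\ge|j||\nab\vp|-\hal\eta^{-2}|\nab\vp|^2 .$$
On $\mathcal B$ the gradient bounds give $\int_{\mathcal B}|j||\nab\vp|\le C\ep'^{-\beta}(\ep'^{3\beta}+r^{1/4})=o(1)$. Next, $\int|j||\nab\vp|\ge\int\vp(\mu-\curl A)$. Replacing $\curl A$ by $2\pi$ in this integral costs at most the magnetic energy plus $\int\vp^2/(2\lambda^2R^2)\le Cm^2/\lambda^2$. Moreover $\int_{\mathcal B}(\curl A)^2\le Cm/\lambda^2+o(1)$, and $\eta^2=\eta^2(a)(1+O(rm))$ on $B_a$. With \eqref{jac} we obtain
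\begin{equation}\label{dual}
G\ge\sum_{a\in\A}\Big(\eta^2(a)\int_{B_a}e+2\pi d_a\vp(a)\Big)+\int_{\om'\setminus\mathcal B}\eta^2\Pi+\D(\vp)-\frac{Cm^2}{\lambda^2}-o(1).\end{equation}

{\em Step 3: counting.} We insert \eqref{crude}, \eqref{sharp} and \eqref{Dphi} in \eqref{dual}. The terms containing $\Pi$ produce the last two terms of $\Y/2$. For the others, we regard $a\in\A$ as made of $|d_a|$ units. One unit at each point of $S'$ is called principal, and is provisionally credited with the energy $c_r$. Every other unit has energy $c_r-C\beta\lr$.

A principal unit at $a\in S$ contributes at least $\eta^2(a)(c_r-2\pi m)+2\pi\eta(a)\psi(a)$, since $\zeta\eta\ge(1-\chi)\psi$ by \eqref{zeta} and \eqref{psi}. Here $\psi(a)=\int\psi\,d\delta^r_a+O(r)$, and $rR^2\to0$.

A principal unit at $a\in S'\setminus S$, together with its term in \eqref{Dphi}, contributes by \eqref{chem} at least
$$\eta^2\Big(2\pi\zeta-\pi(1-\chi)^2\lr+\pi\chi^2\log\frac1{\ell_0}-C\Big)(a),$$
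with $C$ independent of $\ell_0$. By \eqref{zeta} this exceeds $\eta^2(a)$ for $\ell_0$ small. We fix such an $\ell_0$.

Every other unit contributes at least $\eta^2(a)\lr$. If it is negative, this is because $c_r=99\pi\lr+\gamma$ while $\vp\le\eta^2(\lr+C)$. If it is positive and $\chi(a)<1$, it follows from \eqref{zeta}. If it is positive and $\chi(a)=1$, then $\dist(a,S')<r^{3/4}$, so $\tilde\psi(a)\ge\eta(a)(\frac34\lr-C)$. The contribution is then at least $\eta^2(a)\big((\frac\pi2-C\beta)\lr-C\big)$.

Finally, the credit given to $a\in S'\setminus I$ was too large by $C\beta\lr\eta^2(a)$. Each such $a$ has a non-principal unit within distance $r^{3/4}$, and each unit is that close to at most nine points of $S'$. For $\beta$ small the non-principal units therefore pay for these deficits and for the rest of $\Y$.
\end{proof}

\section{Lower bound by splitting the Coulomb kernel}

The proof of the next proposition is postponed to Section 6.

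\begin{pro}\label{split} There are radial functions $P,Q\ge0$, with $P$ continuous away from $0$ and $\int|\xi|^2Q<\infty$, such that $\widehat P+Q=1/(2\pi|\xi|^2)$ and the following holds.
\begin{enumerate}
\item $\int P=\hal$, and $P(x)=-\log|x|+H_0+\hal+O(|x|^2)$ near $0$.
\item For some $c>0$ and $\tau_0\in(0,\frac1{10})$, $P(x)\ge c(|x|-\ell)^2$ when $|x|\le\ell+2\tau_0$.
\item $Q=\int_0^\infty Q_t\frac{dt}{2t}$, where the $Q_t\ge0$ are radial Schwartz functions vanishing on $\Lambda^*\setminus0$, and
\begin{equation}\label{rule}
\frac14\int|x|^2P+\frac1{16\pi^2}\int_0^\infty\sum_{\xi\in\Lambda^*\setminus0}\Delta Q_t(\xi)\frac{dt}{2t}=\frac\sigma{2\pi}.\end{equation}
\end{enumerate}
\end{pro}
Both terms on the left of \eqref{rule} are nonnegative, so $P$ has a finite second moment. We define the \emph{excess}
$$\E=\Y+\int|\vartheta*\nu|^2+\sum_{\substack{a,a'\in S\\0<|a-a'|\le\ell+\tau_0}}\eta(a)\eta(a')\big(|a-a'|-\ell\big)^2 .$$
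With $\tilde\eta=\eta\1_\omega$ and $J(y)=\int\big(\hal\tilde\eta(x+y)+\hal\tilde\eta(x-y)-\tilde\eta(x)\big)d\nu(x)$, we also set
\begin{gather*}
T_1=\int_{|\xi|>1/4}Q|\widehat\nu|^2,\qquad T_2=\hal\iint P(y)\big(\tilde\eta(x+y)-\tilde\eta(x)\big)^2dx\,dy,\\
T_3=\hal\int V\psi^2+2\pi\int g\psi+2\pi\int PJ .\end{gather*}

\begin{pro}\label{low} We have $|T_3|\le Cb$ and
$$G\ge M+c\,\E+\pi(T_1+T_2)-T_3-\frac{Cm^2}{\lambda^2}-o(1).$$
\end{pro}
\begin{proof} Write $P[\nu]=\iint P(x-y)\,d\nu\,d\nu$. By Plancherel's formula, \eqref{theta} and $\widehat P\le\hal$,
$$2\pi\int\psi\,d\nu-\hal\int|\nab\psi|^2=\pi\int\frac{1-\widehat\vartheta^2}{2\pi|\xi|^2}|\widehat\nu|^2\ge\pi\Big(P[\nu]+\int|\vartheta*\nu|^2+T_1\Big).$$
Let $\nu_S=\nu+\tilde\eta=\sum_S\eta(a)\delta_a^r$. Since $P$ is even with integral $\hal$,
$$P[\nu]=P[\nu_S]-\int\tilde\eta\,d\nu_S+\hal\int\tilde\eta^2+T_2-2\int PJ .$$
The diagonal terms of $P[\nu_S]$ add up to $(\lr+H_0+\hal)\sum_S\eta^2(a)+o(1)$. The other terms are nonnegative, and control the last sum in $\E$ up to $O(rR^2)$. Also $\int\tilde\eta\,d\nu_S\le\sum_S\eta^2(a)+o(1)$. When we insert this in Proposition \ref{red}, the multiples of $\sum_S\eta^2(a)$ cancel by \eqref{chem}. This gives the lower bound.

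The first two terms of $T_3$ are $O(b)$, by \eqref{psi}, \eqref{int1} and the bounds on $V$ and $g$. If $k=0$, the integrand of $J(y)$ vanishes unless $|s-w|\le|y|$, so $|J(y)|\le CR(1+|y|)$. If $k>0$, we use Taylor's formula where $s\ge2w+2|y|$, and the size of $\eta$ elsewhere:
\begin{equation}\label{J}
|J(y)|\le C|y|^2\int_\omega\eta^2s^{-2}+CR(w+|y|)\min\Big(1,\frac{w+|y|}R\Big)^k .\end{equation}
In both cases $|J(y)|\le Cb(1+|y|^2)$, which concludes the proof.
\end{proof}

\section{Upper bound}

\begin{pro}\label{up} We have $\min G\le M+Cb$. If $k>1$, then $\min G\le M-\sigma\int|\nab\eta|^2+o(1)$.
\end{pro}
\begin{proof} We take $\curl A=2\pi$. If $\curl v=2\pi(\sum_i\delta_{x_i}-1)$ in $\om'$, then $v+A$ is the gradient of a phase defined modulo $2\pi$. With modulus $f$, the resulting configuration has energy
$$\int\eta^2\Big(\hal|\nab f|^2+\hal f^2|v|^2+\frac{(1-f^2)^2}{4\ep'^2}\Big).$$

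{\em Step 1: ending the lattice.} Consider the hexagonal Voronoi cells of $\Lambda$. List those that meet $\p\omega$ as $C_1,C_2,\dots$, in the order of the projections of their centres on this curve. Consecutive cells are at bounded distance. Choose $n_i\in\{0,1\}$ such that the sums $t_l=\sum_{i\le l}(n_i-|C_i\cap\omega|)$ all lie in $[-1,1]$. Let $\omega'$ be the union of the cells contained in $\omega$ and of the $C_i$ with $n_i=1$. Then $|\omega'|=|\omega|+O(1)$.

Each function $(n_i+t_{i-1})\1_{C_i}-\1_{C_i\cap\omega}-t_i\1_{C_{i+1}}$ has integral zero. It is therefore the divergence of a bounded field supported in a disc of bounded radius. We carry the last $t_l$ out of $\om'$ in the same way, along $O(w)$ further cells. Summing, we get a bounded field $X_0$ with $\dv X_0=\1_{\omega'}-\1_\omega$ in $\om'$. It is supported in the union of $\{|s-w|\le C\}$ and a corridor of area $O(w)$.

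Integrating along the normals, we also find $X_1$ vanishing in $\omega$, with $\dv X_1=\1_\omega-1$ and $|X_1|=(w-s)_+(1+O(w/R))$. Put $v_\p=2\pi(X_0+X_1)^\perp$, so that $\curl v_\p=2\pi(\1_{\omega'}-1)$.

{\em Step 2: the undeformed lattice.} Let $\vt=-\nab^\perp H$. By symmetry its tangential component vanishes on the sides of the cells. Hence $v=\vt\1_{\omega'}+v_\p$ is admissible, with vortices at the points $p\in\Lambda\cap\omega'$. Let $f=f_0(|x-p|/\ep')/f_0(r/\ep')$ in each $B(p,r)$, and $f=1$ elsewhere.

By the standard decay $1-f_0(t)=O(t^{-2})$, $f_0'(t)=O(t^{-3})$, the unweighted energy of $(f,\vt)$ in one cell is $\et+O(r)$. Of this, $\frac\pi2+O(r)$ is potential energy and $2\pi m+O(r)$ is kinetic energy. For $k=0$ the total is at most $\et|\omega|+\frac23\pi^2w^3|\p\om'|+O(R)$. For $k>0$, the central symmetry of the cells and \eqref{int1} give at most $\et\int\eta^2+Cb$. By \eqref{M} the first assertion follows.

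{\em Step 3: the case $k>1$.} We displace the lattice, as Sheehy-Radzihovsky \cite{sr} do for condensates, and add a corrector to the phase. Let
$$Y=\chi_m\nab\log\eta^2,\qquad U=\frac m{2\pi}Y,\qquad T(x)=x+U(x).$$
Then $|D^jU|\le C_jms^{-1-j}$, and $T$ is a diffeomorphism equal to the identity on $\{s\le m\}$. Let $H_1$ be periodic with $\Delta H_1=H$. We take the modulus $f\circ T$ and
$$v=DT^{\sf T}(\vt\1_{\omega'})\circ T+2\pi U^\perp+\pi DU^{\sf T}U^\perp+\nab\big(Y\cdot(\nab^\perp H_1)\circ T\big)+v_\p .$$
This is admissible, because the second and third terms together have curl $2\pi(\det DT-1)$. By \eqref{int2} the energy in $\{s<6m\}$ is $o(1)$, so we may insert the cutoff $\chi_{3m}$. Replacing the factor $f^2$ by $1$, except in the square of the first term of $v$, also costs $o(1)$.

The energy density is then a finite sum of terms $\phi\cdot(F\circ T)$. Here $|D^j\phi|\le C_j\eta^2s^{-j}$, and $F$ is periodic with $\langle|F|\rangle\le Cm$. Changing variables by $T$, expanding $F$ in a Fourier series and integrating by parts three times, we get
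$$\Big|\int\chi_{3m}\,\phi\,(F\circ T-\langle F\rangle)\Big|\le Cm\int_{s>m}\eta^2s^{-3}=o(1).$$
So each periodic factor may be replaced by its mean.

By sixfold symmetry, $\langle\nab f\otimes\nab f+f^2\vt\otimes\vt\rangle=2\pi m\,{\rm Id}+O(r)$. For a constant vector $Y$, the field $v_Y=\nab(Y\cdot\nab^\perp H_1)$ is even and has mean zero, while $\vt$ is odd. Fourier series give
$$\langle|v_Y|^2\rangle=\frac\sigma2|Y|^2,\qquad\langle\vt\otimes\nab^\perp H_1\rangle=\frac\sigma2{\rm Id}.$$
Up to $O(m^4s^{-3}+r)$, the averaged density is therefore $\eta^2$ times
$$2\pi m(1+\dv U)+\frac\pi2+\Big(\frac{m^2}2+\frac\sigma4\Big)|Y|^2+\frac\sigma2\dv Y=\et+\Big(m^2+\frac\sigma2\Big)\Big(\dv Y+\hal|Y|^2\Big).$$
Integrating by parts and using \eqref{int2}, we find the energy $\et\int\eta^2-(2m^2+\sigma)\int|\nab\eta|^2+o(1)$. We conclude by \eqref{M}.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

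Since $T_1,T_2\ge0$, Propositions \ref{low} and \ref{up} give
\begin{equation}\label{exc}\min G=M+O(b),\qquad\E\le Cb .\end{equation}
For $k=0$ we have $|\omega|=N-wR|\p\om|+O(w^2)$, so \eqref{M} yields the expansion in Theorem \ref{th2}.

\subsection{The excess counts the defects}

\begin{lem}\label{liou} Let $X\subset\mr^2$ be a set in which every distance less than $\ell+\tau_0$ between distinct points equals $\ell$. If $\sum_{a\in X}\vartheta(\cdot-a)\equiv1$, then $X$ is a copy of $\Lambda$.
\end{lem}
\begin{proof} The set $X$ is separated and $\vartheta$ decays, so the Voronoi cells $C_a$ are uniformly bounded. By Fejes T\'oth's theorem on disc packings \cite{ft}, $|C_a|\ge1$, with equality only if $C_a$ is a regular hexagon centred at $a$. Call $a$ perfect in that case.

If $|C_a|$ is close enough to $1$, then by compactness $a$ has six neighbours close to the vertices of a regular hexagon of side $\ell$. The twelve short distances among these seven points then equal $\ell$, so $a$ is perfect. Thus $|C_a|\ge1+c$ for imperfect $a$, with $c>0$.

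For large $t$ let $h=\vartheta*(1+|x/t|^2)^{-2}$, so that $|D^jh|\le C_jt^{-j}h$. By hypothesis $\sum_Xh(a)=\int h$ and $\sum_X\Delta h(a)=0$. For perfect $a$, with a universal $c_0$,
$$\int_{C_a}h=h(a)+c_0\Delta h(a)+O(t^{-3}h(a)).$$
For imperfect $a$ we have $\int_{C_a}h\ge h(a)+c_0\Delta h(a)+\frac c2h(a)$. Adding up, the sum of $h(a)$ over the imperfect points is at most $Ct^{-3}\int h\le C/t$. As $h\to1$ pointwise, every point is perfect, and the lemma follows.
\end{proof}

We view $\E$ as a measure, placing each term of a sum at its point $a$. Let $K\subset\om$ be compact, so that $\eta\ge c$ near $RK$.

\begin{pro}\label{def} Given $L$ and $\tau$, there are $L',c_1>0$ such that the following holds for $\ep$ small. If $x\in RK$ and $\E(B(x,L'))<c_1$, then $x$ is a defect point neither of $S$ nor of $RZ_\ep$. Moreover, near $B(x,L)$ the zeros have degree $+1$ and correspond one to one to the points of $S$, at distance at most $2r$. The remaining points of $RK$ can be covered by at most $C\E$ unit discs.
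\end{pro}
\begin{proof} Suppose that $\ep\to0$, $L'\to\infty$ and $\E(B(x,L'))\to0$ along a sequence. The $\ell_0$-separated sets $S-x$ converge locally, along a subsequence, to a set satisfying the hypotheses of Lemma \ref{liou}. This proves the claim for $S$, which we use with $L+1$ and $\tau/2$.

If $c_1$ is small, the definition of $\Y$ shows that all points of $\A\cap B(x,L+2)$ lie in $S\cap I$. By Lemma \ref{zeros}, there is no zero in $B(x,L+1)$ outside the discs $B(a,2r)$. Each of these discs contains at most one zero, because $4\pi/5>\pi\log2$. Since $d_a=1$, it contains exactly one, of degree $+1$.

Finally, a maximal $1$-separated set of points with $\E(B(x,L'))\ge c_1$ has at most $C\E$ elements.
\end{proof}
Together with \eqref{exc}, this proves the bounds on ${\rm Def}_\ep(K)$ in Theorem \ref{th2}.

\subsection{The orientation}
Orientations of bounded variation are familiar from dislocation models, see Lauteri-Luckhaus \cite{ll}. Here a direct argument is available.

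Apply Proposition \ref{def} with $L=10$ and $\tau$ much smaller than $\tau_0$. Call $x$ good if $\E(B(x,L'))<c_1$. For good $x$, the bonds of $S$ of length at most $\ell+\tau_0$ triangulate $B(x,5)$. Let $y$ be an orientation-preserving piecewise affine map sending this triangulation to that of $\Lambda$. It is unique up to a translation and multiplication by a sixth root of unity.

Let $e_x^2$ be the sum of $(|a-a'|-\ell)^2$ over the bonds in $B(x,8)$. A triangle is determined by its sides, and adjacent triangles share a side. Hence, in complex notation, there is $z\in S^1$ with
\begin{equation}\label{loc}|\p y-z|+|\bar\p y|\le Ce_x\quad\text{in }B(x,5).\end{equation}
For $l=\pm6$, the functions $\Phi_l=(\p y)^l$ and $F_l=l(\p y)^{l-1}\bar\p y$ do not depend on the choice of $y$. They are thus defined on the union of these discs, and we extend them by $0$. In $B(x,5)$,
$$\Phi_l={\rm const}+lz^{l-1}\p y+O(e_x^2),\qquad F_l=lz^{l-1}\bar\p y+O(e_x^2).$$
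Since $\bar\p\p y=\p\bar\p y$, the distribution $\bar\p\Phi_l-\p F_l$ is, in that disc, the divergence of a field of size $O(e_x^2)$. Near the other points it is the divergence of a bounded field. Moreover $\Phi_{-6}$ and $\overline{\Phi_6}$ differ from $\Psi_\ep(\cdot/R)$ by $O(e_x+r)$ in $B(x,5)$.

We patch these relations with a partition of unity at unit scale. In the interior of $RK$, each first derivative of $\Psi_\ep(\cdot/R)$ then has the form $\dv F+F'$, with $\|F\|_{L^2}^2+\|F'\|_{L^1}\le C(\E+1)$. In the original variables this reads
$$\nab\Psi_\ep=\dv F_\ep+F'_\ep,\qquad\|F_\ep\|^2_{L^2}\le Cb/R^2,\qquad\|F_\ep'\|_{L^1}\le Cb/R .$$
As $b\le CR$, the gradients are precompact in $W^{-1,3/2}_{\rm loc}$. Ne\v cas' inequality on discs, $\|f\|_{L^{3/2}}\le C(\|f\|_{W^{-1,3/2}}+\|\nab f\|_{W^{-1,3/2}})$, and $|\Psi_\ep|=1$ give precompactness in $L^1(\om)$. The gradient of any limit is locally a finite measure. If $k>0$ it vanishes, since $b=o(R)$. Theorem \ref{th2} is proved.

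\subsection{The term of order one}
Assume now that $k>1$ and $\lambda=\infty$. Let $D=\int|\nab\eta|^2=\int_\om|\nab\sqrt\rho|^2$. We shall prove that
\begin{equation}\label{claim}T_3\to\frac32\sigma D,\qquad\liminf(T_1+T_2)\ge\frac\sigma{2\pi}D.\end{equation}

By \eqref{exc}, $\E\le Cm^3=o(R^2)$. By Proposition \ref{def}, outside a subset of $RK$ of area $o(R^2)$, the set $S$ is as close as we wish to a copy of $\Lambda$, on discs as large as we wish. Consequently the rescaled measure $R^{-2}\nu(R\,\cdot)$ tends weakly to $0$ in $\om$.

The same fact gives an \emph{averaging principle}. Consider a quadratic expression in convolutions of $\nu$ with $\Gamma$ or with Schwartz functions. Suppose that, when $\nu$ is replaced by $\sum_{\Lambda'}\delta_p-1$, its mean is the same for all copies $\Lambda'$. Then after rescaling it converges weakly in $\om$ to $\rho$ times this mean.

\medskip
{\em The term $T_3$.} We have $\Gamma*(\sum_\Lambda\delta_p-1)=H$ by \eqref{theta}. The function $\rho\dist(\cdot,\p\om)^{-2}$ is integrable, so the boundary contributes nothing in the limit, and
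$$\int V\psi^2\to\sigma\int_\om\rho^{3/2}\Delta(\rho^{-1/2})=3\sigma D .$$

Next, $\int(1-\chi_m)g\psi\to0$ by \eqref{int2}. The function $\tilde g=\chi_mg$ satisfies $|D^j\tilde g|\le C_jm\eta s^{-2-j}$. From $\delta_0=\vartheta-\Delta\Gamma/2\pi$ we get
$$\Big|\int\tilde g\psi\Big|=\Big|\int\tilde g\,\Gamma*(\vartheta*\nu)-\frac1{2\pi}\int\Delta\tilde g\,(\Gamma*\psi)\Big|\le C\|\tilde g\|_{L^2}\sqrt\E+C\int\eta|\Delta\tilde g| ,$$
which tends to $0$ by \eqref{int2}.

Finally $J(y)\to0$ for each fixed $y$. Indeed, after rescaling, $R^2$ times its integrand converges locally uniformly, and $R^{-2}\nu(R\,\cdot)\rightharpoonup0$. The region near the boundary is estimated as in \eqref{J}. Since $k>1$, \eqref{J} also gives $|J(y)|\le C(1+|y|^2)$. So $\int PJ\to0$ by dominated convergence, and the first half of \eqref{claim} follows.

\medskip
{\em The terms $T_1$ and $T_2$.} By Fatou's lemma,
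\begin{equation}\label{T2}\liminf T_2\ge\hal\int P(y)\int_\om(y\cdot\nab\sqrt\rho)^2dx\,dy=\frac D4\int|y|^2P.\end{equation}
Consider a circle $\{|\xi|=\kappa\}$, $\kappa>0$, containing $n_\kappa>0$ points of $\Lambda^*$. Let $0\le\Theta\le1$ be a smooth radial function, equal to $1$ on this circle and supported in a thin annulus containing no other point of $\Lambda^*$. Define $v$ by $\widehat v=\Theta\widehat\nu$, and put $\kappa'=2\pi\kappa$.

For a lattice, $v$ is a sum of $n_\kappa$ plane waves of amplitude one. By sixfold symmetry and the averaging principle, after rescaling,
$$v^2\rightharpoonup n_\kappa\rho,\qquad\nab v\otimes\nab v\rightharpoonup\tfrac12\kappa'^2n_\kappa\rho\,{\rm Id}.$$
Let $Y_0\in C_c^\infty(\om;\mr^2)$ and $Y=R^{-1}Y_0(\cdot/R)$. We use Rellich's identity
$$\int(\Delta v+\kappa'^2v)\,Y\cdot\nab v=\int\hal(|\nab v|^2-\kappa'^2v^2)\dv Y-DY:\nab v\otimes\nab v .$$
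The right-hand side tends to $\hal\kappa'^2n_\kappa\int\nab\rho\cdot Y_0$, while $\int(Y\cdot\nab v)^2\to\hal\kappa'^2n_\kappa\int\rho|Y_0|^2$. Applying the Cauchy-Schwarz inequality and optimizing over $Y_0$, we find
$$\liminf\int16\pi^4(|\xi|^2-\kappa^2)^2\Theta^2|\widehat\nu|^2=\liminf\int(\Delta v+\kappa'^2v)^2\ge8\pi^2\kappa^2n_\kappa D .$$
Near the circle, $Q_t(\xi)=\big(\Delta Q_t|_{|\xi|=\kappa}+o(1)\big)(|\xi|^2-\kappa^2)^2/(8\kappa^2)$, and $Q_t\ge0$ everywhere. We apply this to finitely many circles at once, shrink the annuli, and then let the number of circles grow. This yields
$$\liminf\int_{|\xi|>1/4}Q_t|\widehat\nu|^2\ge\frac D{16\pi^2}\sum_{\xi\in\Lambda^*\setminus0}\Delta Q_t(\xi).$$
Fatou's lemma in $t$, \eqref{T2} and the identity \eqref{rule} complete the proof of \eqref{claim}.

\subsection{End of the proof of Theorem \ref{th1}}
By \eqref{claim} and Propositions \ref{low} and \ref{up},
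$$M-\sigma D+c\,\E-o(1)\le\min G\le M-\sigma D+o(1).$$
With \eqref{M} this is item 1. It also shows that $\E\to0$. Item 2 now follows from Proposition \ref{def} and Lemma \ref{zeros}.

For item 3, choose smooth simply connected domains with $K\subset\om_1\Subset\om_2\Subset\om$. For $\ep$ small all points of $R\overline{\om_2}$ are good. The local maps $y$ of Section 5.2 therefore continue to one piecewise affine map on $R\om_2$, sending $S$ into $\Lambda$. By \eqref{loc}, $\int\dist^2(Dy,SO(2))\le C\E$.

By the rigidity theorem of Friesecke-James-M\"uller \cite{fjm}, this integral controls the squared $L^2$ distance from $Dy$ to one rotation, with a constant invariant under dilations of the domain. Together with Poincar\'e's inequality it gives a rigid motion $y_0$ such that
$$\int_{R\om_2}|Dy-Dy_0|^2+R^{-2}|y-y_0|^2\le C\E\to0 .$$
Since $Dy$ is constant on triangles of unit size, $Dy-Dy_0\to0$ uniformly on $R\om_1$. Hence $y$ is injective there. Set $\Lambda_\ep=R^{-1}y_0^{-1}(\Lambda)$ and $p(z)=R^{-1}y_0^{-1}(y(a))$, where $a$ is the point of $S$ within $2r$ of $Rz$. The left-hand side of \eqref{pos} is then at most $C(\E+r^2R^2)$, which tends to $0$. \qed

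\section{Proof of Proposition \ref{split}}

The pairs $(t,f_t)$ allowed by Theorem A form a closed subset of the product of $(0,\infty)$ with the Schwartz space. By the Jankov-von Neumann theorem we may therefore choose $f_t$ measurably in $t$. Put
$$g_t=e^{-\pi t|x|^2},\qquad P_t=g_t-f_t,\qquad Q_t=\widehat f_t,$$
and let $P$ and $Q$ be the integrals of $P_t$ and $Q_t$ against $dt/2t$.

Theorem A says nothing on the size of $f_t$. We recover what we need from Poisson's formula; identities of this kind for sharp auxiliary functions go back to \cite{ck,cm}. Below, $\sum'_p$ and $\sum'_\xi$ run over $\Lambda\setminus0$ and $\Lambda^*\setminus0$. At these points $P_t$, respectively $Q_t$, attains its minimum $0$. So its gradient vanishes there and its Laplacian is nonnegative. Let
$$\theta(t)={\sum_\xi}'\,\widehat g_t(\xi)=1-\frac1t+{\sum_p}'g_t(p),\qquad\widehat g_t(\xi)=t^{-1}e^{-\pi|\xi|^2/t}.$$
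Poisson's formula, applied to $x\cdot\nab P_t$, $P_t$, $|x|^2P_t$ and $\Delta f_t$, gives in turn
\begin{align}
&\int P_t=t\theta'(t),\label{p1}\\
&\int Q_t=f_t(0)=1-\theta-t\theta'={\sum_p}'(\pi t|p|^2-1)g_t(p),\label{p2}\\
&4\pi^2\int|x|^2P_t+{\sum_\xi}'\Delta Q_t(\xi)={\sum_\xi}'\Delta\widehat g_t(\xi),\label{p3}\\
&4\pi^2\int|\xi|^2Q_t+{\sum_p}'\Delta P_t(p)={\sum_p}'\Delta g_t(p).\label{p4}
\end{align}
The right-hand side of \eqref{p4} equals $4\pi t-4\pi^2\sum'_\xi|\xi|^2\widehat g_t(\xi)\le4\pi t$. Hence $\int|\xi|^2Q_t\le Ct$ for all $t$, and
\begin{equation}\label{mom}
\int Q_t\le Cte^{-\pi t\ell^2},\qquad\int|\xi|^2Q_t\le Ct^2e^{-\pi t\ell^2}\qquad(t\ge1).\end{equation}
Since $Q_t\ge0$, these moments bound $\|f_t\|_\infty$ and $\|D^2f_t\|_\infty$. For $t\le1$ it follows that $P_t(x)\le P_t(0)+Ct|x|^2\le Ct(1+|x|^2)$. Thus $P$ is continuous away from $0$, and $\int|\xi|^2Q<\infty$.

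\medskip
{\em Item 1).} As $\theta(0^+)=0$ and $\theta(\infty)=1$, \eqref{p1} gives $\int P=\hal$. By Fubini's theorem,
$$\widehat P+Q=\int_0^\infty\widehat g_t\,\frac{dt}{2t}=\frac1{2\pi|\xi|^2}.$$
Comparing Fourier coefficients shows that $H(x)=\int_0^\infty\big(\sum_{p\in\Lambda}g_t(x+p)-\frac1t\big)\frac{dt}{2t}$. Therefore
$$P(x)-H(x)-\hal=\int_0^\infty\Big(-f_t(x)-{\sum_p}'g_t(x+p)+\frac1t-t\theta'(t)\Big)\frac{dt}{2t}.$$
The integrand is even in $x$, and vanishes at $x=0$ by \eqref{p2}. For $|x|\le\ell/2$ its Hessian is $O(t)$ when $t\le1$, and $O(e^{-ct})$ when $t\ge1$. So the integral is $O(|x|^2)$. It remains to recall that $H=-\log|x|+H_0+O(|x|^2)$.

\medskip
{\em Item 2).} Regard $f_t,g_t,P_t$ as functions of $\varrho=|x|$. Then $f_t(\varrho)=\int Q_t(\xi)J_0(2\pi\varrho|\xi|)\,d\xi$, where the Bessel function satisfies $|J_0''(z)|\le Cz^{-1/2}$. By H\"older's inequality and \eqref{mom}, for $\varrho\ge\ell/2$ and $t\ge1$,
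$$|f_t''(\varrho)|\le C\int|\xi|^{3/2}Q_t\le Ct^{7/4}e^{-\pi t\ell^2}.$$
On the other hand, $g_t''\ge ct^2e^{-\pi t\ell^2}$ on $[\ell/2,\ell+1/t]$ for large $t$. So for $t\ge t_0$, with $t_0$ large, $P_t''\ge\frac c2t^2e^{-\pi t\ell^2}$ on this interval, while $P_t(\ell)=P_t'(\ell)=0$. On $[0,\ell/2]$ we have $P_t\ge e^{-\pi t\ell^2/4}-Cte^{-\pi t\ell^2}>0$. Integrating over $t\in[t_0,2t_0]$ gives item 2, with $\tau_0=1/(4t_0)$.

\medskip
{\em Item 3).} We integrate \eqref{p3} against $dt/2t$. By scaling, $\int_0^\infty|\Delta\widehat g_t(\xi)|\,dt/t=C|\xi|^{-4}$, which is summable over $\Lambda^*\setminus0$. The right-hand side thus becomes
$${\sum_\xi}'\Delta\frac1{2\pi|\xi|^2}={\sum_\xi}'\frac2{\pi|\xi|^4}=8\pi\sigma .$$
Dividing by $16\pi^2$ gives \eqref{rule}. \qed

\end{document}
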